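\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[hidelinks]{hyperref}
\floatstyle{boxed}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\setlist{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Cov}{Cov}
\title{\bfseries Semidefinite Roofs and the Exact Approximability of\\ Local Submodular Sums under Matroid Constraints}
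\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the approximability of maximizing a sum of nonnegative submodular functions of bounded arity under a matroid constraint, for every family of permitted summands. The threshold is the worst ratio between the best multilinear value below a point and a semidefinite concave roof at that point. A deterministic polynomial-time algorithm comes arbitrarily close to this ratio over every matroid and every down-closed polytope. Exceeding it is Unique-Games-hard, and hence NP-hard by the recently announced proof of the Unique Games Conjecture. For matroid bases, and for monotone summands, the threshold is the correlation gap of the family.

In particular, the threshold is exactly $1/2$ for maximum cut, maximum directed cut, and nonnegative DR-submodular quadratics. It is $3/4$ for maximum vertex coverage and $1-(1-1/d)^d$ for monotone summands of arity $d$. The known linear-programming algorithms for these problems are therefore optimal. For nonnegative DR-submodular cubics our algorithm is optimal, and its ratio is a computable constant in $[8/17,\,0.4963)$.

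The reduction rests on a transversal matroid on the hypercube. Every dictator is a base, whereas an independent set without influential coordinates behaves like a point of a prescribed lower box. Partition matroids cannot play this role: for them we approximate maximum cut within a constant above $1/2$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We study the problem
\begin{equation}\label{eq:problem}
 \max\{f(S):S\in\I\},\qquad f(S)=\sum_b w_b\,g_b(S\cap N_b),
\end{equation}
where $\I$ is the family of independent sets of a matroid and $w_b\ge0$. The \emph{local functions} $g_b$ come from a fixed family $\Lambda$ of nonnegative submodular functions of arity at most $d$. They need not be monotone. We call $f$ a \emph{$\Lambda$-sum}. The continuous counterpart of \eqref{eq:problem} maximizes the multilinear extension $F$ of $f$ over a down-closed polytope $\K\subseteq[0,1]^n$. These models contain cuts, directed cuts, and bounded-frequency coverage. They also capture all nonnegative diminishing-returns (DR) submodular polynomials of degree at most three.

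Du~\cite{Du26} approximates such problems by maximizing a concave upper bound, called a \emph{roof}, and then decreasing the coordinates of the optimizer. This \emph{downward recovery} gives $1/2$ for quadratics and $8/17$ for cubics, and both factors are sharp for the linear roofs of that paper. Its computational-hardness bound, however, is $0.828$. This leaves open whether the losses belong to the problem or to the method. The question arises already for maximum cut, where semidefinite programming gives $0.878$ without constraints~\cite{GW95} and $0.858$ under a constant number of cardinality constraints~\cite{MPV25}.

We answer the question for every $\Lambda$. With the right roof, downward recovery is optimal among all polynomial-time algorithms.

\subsection{Two threshold theorems}
The \emph{semidefinite roof} $L_f(x)$ is the value of the basic semidefinite relaxation of $f$ with its marginals fixed at $x$; see Definition~\ref{def:roof}. The \emph{lower-box value} is
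\[
 B_f(x)=\max\{F(y):0\le y\le x\}.
\]
For a local function $g$, write $G$ for its multilinear extension and $g^+$ for its concave closure. Put
\begin{equation}\label{eq:constants}
 \rho(\Lambda)=\inf_{f,\,x}\frac{B_f(x)}{L_f(x)},\qquad
 \kappa(\Lambda)=\inf_{g\in\Lambda,\,x}\frac{G(x)}{g^+(x)}.
\end{equation}
The first infimum ranges over $\Lambda$-sums on all finite ground sets, and both omit zero denominators. The number $\kappa(\Lambda)$ is the \emph{correlation gap} of $\Lambda$. Throughout, the functions in $\Lambda$ have rational values and are not all zero. We write $\Lambda_d$ for the family of all such functions of arity at most $d$, and $\rho_d=\rho(\Lambda_d)$.

A problem is \emph{UG-hard} if a gap version of Unique Games reduces to it in polynomial time (Section~\ref{sec:ug}). A proof of Khot's Unique Games Conjecture~\cite{Khot02} was recently announced in~\cite{OpenAI26}. By that theorem, every UG-hardness statement below is an NP-hardness statement. Our proofs do not otherwise use it.

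\begin{theorem}[Independent sets and down-closed polytopes]\label{thm:main}
Fix $\Lambda\subseteq\Lambda_d$ and $\eps>0$.
\begin{enumerate}[label=(\alph*)]
\item A deterministic polynomial-time algorithm approximates \eqref{eq:problem} within $\rho(\Lambda)-\eps$ for every $\Lambda$-sum and every matroid. The same factor holds for $F$ over a down-closed polytope, up to any prescribed additive error.
\item Approximating either problem within $\rho(\Lambda)+\eps$ is UG-hard. This holds even for direct sums of transversal matroids of constant size, and for their independence polytopes.
\item If $\Lambda$ is finite or $\Lambda=\Lambda_d$, then $\rho(\Lambda)$ is computable to any prescribed accuracy.
\end{enumerate}
\end{theorem}

\begin{theorem}[Bases and monotone components]\label{thm:bases}
Fix $\Lambda\subseteq\Lambda_d$ and $\eps>0$. Maximizing a $\Lambda$-sum over the bases of a matroid has a deterministic polynomial-time $\kappa(\Lambda)$-approximation. The factor $\kappa(\Lambda)+\eps$ is UG-hard on the matroids of Theorem~\ref{thm:main}(b). Moreover $\kappa(\Lambda)\le\rho(\Lambda)$, with equality if every function in $\Lambda$ is monotone.
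\end{theorem}

Table~\ref{tab:main} evaluates the two constants for the standard families. The closed-form factors were already attained by linear programming and pipage rounding~\cite{AS04,CCPV11,MPV25,Du26}; what is new is that they cannot be improved. In the last row the optimal algorithm is also new.

\begin{table}[htbp]
\centering\small
\caption{Approximation thresholds under a general matroid, for $d\ge2$. A zero means that no constant factor is attainable. The entries are proved in Section~\ref{sec:values}.}\label{tab:main}
\begin{tabular}{@{}lll@{}}\toprule
Local functions & Independent sets, $\rho$ & Bases, $\kappa$\\\midrule
Cut edges & $1/2$ & $1/2$\\
Directed edges; all quadratics & $1/2$ & $0$\\
Vertex coverage & $3/4$ & $3/4$\\
Coverage of frequency $d$; all monotone of arity $d$ & $1-(1-1/d)^d$ & same\\
Cut hyperedges of size $d$ & $1-(1-1/d)^d-d^{-d}$ & same\\
Concave-cardinality functions of arity $d$ & $1-(1-1/d)^{d-1}$ & same\\
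All cubics & $\rho_3\in[8/17,\,0.4963)$ & $0$\\\bottomrule
\end{tabular}
\end{table}

\subsection{The mechanism}
The hardness proof needs a constraint with two properties that appear to conflict. It must accept every dictator of a long code. It must also confine every low-influence solution to a lower box at almost every point of the code. A cardinality constraint controls only the mean, so a half-space can concentrate all its mass in one region. Gaussian rounding exploits this freedom.

We use a transversal matroid instead. Place a slot of capacity $p$ at each point $\omega$ of the $p$-biased hypercube, and let it serve the points obtained by setting one coordinate of $\omega$ to one. If all slots use coordinate $j$, they serve exactly the $j$th dictator. A smoothed function without influential coordinates, however, is nearly constant on the whole neighborhood of a typical slot. The slots then cannot move its mass, and its density stays essentially below $p$.

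The algorithm projects a semidefinite solution to constant dimension, groups the coordinates into boundedly many types, and tries all choices of types to keep. Under a matroid constraint the optimum may be a negligible fraction of the total weight, so every error must be multiplicative. We achieve this by always keeping the coordinates with small marginals and treating their occurrences as unrelated variables in the analysis.

\subsection{Relation to prior work}
\paragraph{Matroid constraints.}
Pipage rounding is due to Ageev and Sviridenko~\cite{AS04} and was extended to matroids in~\cite{CCPV11,Von13}. Makarychev, Pittu, and Vakilian~\cite{MPV25} use it to obtain $1/2$ for maximum cut over matroid bases. Matroid-constrained vertex coverage is studied in~\cite{HS23}, and an integrality gap for a moment relaxation of it in~\cite{Rez26}. The strongest earlier hardness bounds known to us for these graph problems come from cardinality constraints. They are about $0.858$ for cuts and $0.929$ for vertex coverage~\cite{AS19}, and $0.828$ for directed cuts~\cite{Du26}. Feige's bound $1-1/e$ for coverage~\cite{Fei98} does not give the threshold at a fixed frequency.

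\paragraph{Value oracles.}
For a general nonnegative submodular function under a matroid constraint, Aggarwal and Du obtain $2\sqrt3-3-\eps$~\cite{AD26}. The oracle barrier $0.478$ of~\cite{OV11} was recently lowered to $8/17$~\cite{FK26} and to about $0.47044$~\cite{AL26}. Such barriers transfer to succinctly encoded functions~\cite{DV12}. They do not apply at bounded arity, where the entire objective can be read.

\paragraph{Semidefinite thresholds.}
Raghavendra~\cite{Rag08} proved that the basic semidefinite gap is the Unique-Games threshold of every unconstrained constraint-satisfaction problem. Raghavendra and Steurer~\cite{RS09} attained the gap by dimension reduction and variable folding. For a global cardinality constraint, related results are due to Raghavendra and Tan~\cite{RT12} and, under the Small-Set Expansion Hypothesis, to Ghoshal and Lee~\cite{GL23}.

We take the dictatorship test from~\cite{Rag08}, its composition with Unique Games from~\cite{KKMO07}, and folding from~\cite{RS09}. A maximum over neighbors also appears in the vertex-expansion reduction of~\cite{LRV13}. The new ingredients are the matroid of Section~\ref{sec:gadget} and a form of folding that stays below given marginals and has only multiplicative errors.

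\subsection{Organization and proof routes}
Part~\ref{part:alg} defines the roof and proves Theorem~\ref{thm:main}(a) and~(c). Part~\ref{part:hard} constructs the matroid and proves Theorem~\ref{thm:main}(b) and Theorem~\ref{thm:bases}. It does not depend on Section~\ref{sec:folding}. Part~\ref{part:values} evaluates the thresholds and treats continuous polynomials and partition matroids. Appendix~\ref{app:invariance} recalls the proof of the invariance principle in the form we use.

\part{An optimal roof-and-recovery algorithm}\label{part:alg}
\section{Local sums and the semidefinite roof}\label{sec:model}
This section fixes the model and shows that the roof can be optimized to the accuracy needed for recovery.

\subsection{Local functions and roofs}
We identify sets with Boolean vectors. In a $\Lambda$-sum on the ground set $N=[n]$, each $N_b$ is an ordered tuple of distinct coordinates whose length is the arity of $g_b$. The value $F(x)$ is the expectation of $f$ when each $i$ is selected independently with probability $x_i$. Thus $F(x)=\sum_bw_bG_b(x_{N_b})$. The concave closure $g^+(x)$ is the largest expectation of $g$ under a law with marginals $x$. Put $M_f=\sum_bw_b\max g_b$.

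\begin{definition}[Semidefinite roof]\label{def:roof}
A \emph{solution} for $f$ at $x\in[0,1]^N$ consists of laws $\mu_b$ on $\{0,1\}^{N_b}$ and a symmetric matrix $X$ such that
\begin{equation}\label{eq:sdp}
 X_{ii}=x_i\ \ (i\in N),\qquad
 \E_{\sigma\sim\mu_b}[\sigma_i\sigma_j]=X_{ij}\ \ (i,j\in N_b),\qquad
 X-xx^\top\succeq0.
\end{equation}
Its \emph{value} is $\sum_bw_b\E_{\mu_b}g_b$. The roof $L_f(x)$ is the largest such value.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $f$ be a $\Lambda$-sum.
\begin{enumerate}[label=(\roman*)]
\item $L_f$ is concave and $F(x)\le L_f(x)\le\sum_bw_bg_b^+(x_{N_b})$. If $f=g$ has one component, then $L_f=g^+$.
\item $B_f(x)$ is attained at a point with every $y_i\in\{0,x_i\}$.
\item $F(\lambda y)\ge\lambda F(y)$ for $\lambda\in[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constraints \eqref{eq:sdp} are jointly convex in $(x,X,\mu)$, and each $\mu_b$ has marginals $x_{N_b}$. Any law on $\{0,1\}^N$ with marginals $x$ yields a solution. This proves (i). Part (ii) holds because $F$ is affine in each coordinate. Submodularity makes the Hessian of $F$ entrywise nonpositive, so $\lambda\mapsto F(\lambda y)$ is concave. Since $F(0)\ge0$, part (iii) follows.
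\end{proof}

\subsection{Input and optimization access}
An input lists rational weights and value tables. A matroid is given by an independence oracle. A down-closed polytope $\K$ has polynomially bounded rational encoding and a polynomial-time strong-separation oracle, as matroid polytopes do~\cite{GLS88}. Running times are polynomial for fixed $d$ and $\eps$.

We use pipage rounding in the following form~\cite{CCPV11,Von13}. Given a point $y$ in the independence polytope, respectively the base polytope, it finds an independent set, respectively a base, $S$ with $f(S)\ge F(y)$. It is deterministic here because $F$ can be evaluated exactly.

A \emph{$\delta$-solution} at $x$ consists of laws $\mu_b$ with marginals $x_{N_b}$ and vectors $\bv_i$ of norm at most one such that
\[
 \bigl|\ip{\bv_i}{\bv_j}-\Cov_{\mu_b}(\sigma_i,\sigma_j)\bigr|\le\delta\qquad(i,j\in N_b).
\]
Its value is defined as before. Factoring $X-xx^\top$ turns any solution into a $0$-solution.

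\begin{lemma}[Roof optimization]\label{lem:solve}
For $\delta,\eps'\in(0,1/2)$, one can compute $x\in\K$ and a rational $\delta$-solution at $x$ of value at least $\max_\K L_f-\eps'$. The time is polynomial in the input length and $\log(1/(\delta\eps'))$.
\end{lemma}
\begin{proof}
Consider the rational polytope defined by $x\in\K$, the bounds $|X_{ij}|\le1$, and the linear constraints of Definition~\ref{def:roof}. Using the ellipsoid method~\cite{GLS88}, find a point of it that maximizes
\[
 \sum_bw_b\E_{\mu_b}g_b+\frac{4(M_f+1)}{\delta}\min\{0,\lambda_{\min}(X-xx^\top)\}
\]
within $\eps'$. This function is concave, because $\lambda_{\min}(X-xx^\top)=\min_{\|a\|=1}[a^\top Xa-(a^\top x)^2]$. At the point found it is at least $\max_\K L_f-\eps'\ge-1$, and its first term is at most $M_f$. Hence the value is as claimed and $\lambda_{\min}\ge-\delta/4$. An approximate factorization of $X-xx^\top+(\delta/2)I$ gives the vectors.
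\end{proof}

\section{Folding below the marginals}\label{sec:folding}
We turn a $\delta$-solution at $x$ into a short list of points below $x$. The analysis builds an auxiliary $\Lambda$-sum whose lower-box problem the list nearly solves, and applies the definition of $\rho(\Lambda)$ to that sum.

\subsection{Types and candidate points}
Fix a rational $\eta\in(0,1/2)$ and put
\[
 \theta=\eta^2,\qquad \delta=\frac{\theta}{40d^2}.
\]
Let $k\ge4d^2/(\eta\delta^2)$ be a perfect square and $m\ge d^2/\eta$ a power of two. Consider a $\delta$-solution at $x$ of value $V$. Call $i$ \emph{light} if $x_i<\eta$, and \emph{heavy} otherwise.

Let $\Pi$ be a random matrix with $k$ independent rows, each having four-wise independent uniform entries $\pm1/\sqrt k$. Give the coordinates pairwise independent uniform colors in $[m]$. These choices can be drawn from a sample space of polynomial size~\cite{ABI86}, whose points we call \emph{seeds}.

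For heavy $i$, round $x_i$ down to a multiple $\bar x_i$ of $\delta$. If $\|\Pi\bv_i\|\le2$, round the entries of $\Pi\bv_i$ down to multiples of $\delta/k$ to obtain $\bar\bv_i$; otherwise put $\bar\bv_i=0$. The \emph{type} of $i$ consists of $\bar\bv_i$, $\bar x_i$, and its color. The number of possible types is at most a computable constant $n_0=n_0(d,\eta)$. For a set $A$ of types, define
\begin{equation}\label{eq:candidates}
 y^A_i=\begin{cases}x_i,&i\text{ is light},\\ \bar x_i,&i\text{ is heavy and its type lies in }A,\\0,&\text{otherwise}.\end{cases}
\end{equation}
Every candidate satisfies $0\le y^A\le x$.

\begin{algorithm}[H]
\caption{Semidefinite roof and recovery by types}\label{alg:main}
\small
\textbf{Input.} A $\Lambda$-sum, a down-closed polytope $\K$, and tolerances $\eta,\eps'$.
\begin{enumerate}[leftmargin=*]
\item Compute $x\in\K$ and a $\delta$-solution at $x$ by Lemma~\ref{lem:solve}.
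\item For every seed and every set $A$ of types, evaluate $F(y^A)$.
\item Return the best candidate. For a matroid, apply pipage rounding to it.
\end{enumerate}
\end{algorithm}

A component $b$ is \emph{good} if its heavy coordinates have distinct colors and
\[
 |\ip{\Pi\bv_i}{\Pi\bv_j}-\ip{\bv_i}{\bv_j}|\le\delta\qquad(i,j\in N_b).
\]

\begin{lemma}[Projection]\label{lem:projection}
For some seed, the good components contribute at least $(1-\eta)V$ to the value. For heavy coordinates $i,j$ of a good component, possibly equal,
\begin{equation}\label{eq:seven}
 |\ip{\bar\bv_i}{\bar\bv_j}-\Cov_{\mu_b}(\sigma_i,\sigma_j)|\le7\delta.
\end{equation}
\end{lemma}
\begin{proof}
The variable $\ip{\Pi\bv_i}{\Pi\bv_j}$ has mean $\ip{\bv_i}{\bv_j}$ and variance at most $2/k$. By Chebyshev's inequality, a component fails to be good with probability at most $2d^2/(k\delta^2)+d^2/(2m)\le\eta$. All contributions are nonnegative, so averaging gives the seed. In a good component $\|\Pi\bv_i\|\le2$, and rounding moves each vector by at most $\delta$. It therefore changes an inner product by at most $5\delta$. The projection and the $\delta$-solution each add $\delta$.
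\end{proof}

\subsection{The folded sum}
Fix this seed and discard the components that are not good. In each remaining component $b$, replace every heavy coordinate by its type and every light coordinate $i$ by a \emph{private} coordinate $(b,i)$. The coloring keeps the arguments of each component distinct. The result is therefore a $\Lambda$-sum $f'$, whose ground set we take to be the coordinates that occur in it.

Write $\bar x_c$ and $\bar\bv_c$ for the data of a type $c$. Define two points on the new ground set by
\[
 \hat x_c=\bar x_c,\quad \hat x_{(b,i)}=x_i,\qquad\qquad
 x'_c=(1-\theta)\bar x_c+\theta/2,\quad x'_{(b,i)}=(1-\theta)x_i.
\]
Since $\bar x_c\ge\eta-\delta\ge\eta/2$, we have $x'\le(1+\eta)\hat x$.

\begin{lemma}[Repair]\label{lem:repair}
The sum $f'$ has a solution at $x'$ of value at least $(1-\eta)^2V$.
\end{lemma}
\begin{proof}
For distinct types, prescribe the second moments
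\[
 X'_{cc'}=(1-\theta)\bigl(\ip{\bar\bv_c}{\bar\bv_{c'}}+\bar x_c\bar x_{c'}\bigr)+\theta/4,
\]
and put $X'_{cc}=x'_c$.

\emph{Local laws.} For distinct heavy coordinates $i,j$ of a good component $b$, let
\[
 \Delta_i=\frac{1-\theta}{\theta}(\bar x_i-x_i),\qquad
 \Delta_{ij}=\frac{1-\theta}{\theta}\bigl(\ip{\bar\bv_i}{\bar\bv_j}+\bar x_i\bar x_j-\E_{\mu_b}[\sigma_i\sigma_j]\bigr).
\]
Then $|\Delta_i|\le\delta/\theta$ and, by \eqref{eq:seven}, $|\Delta_{ij}|\le9\delta/\theta$. Write $s_i=2\sigma_i-1$. Let $\nu_b$ set the light coordinates to zero and give the heavy ones the density
\[
 1+\sum_i2\Delta_is_i+\sum_{i<j}(4\Delta_{ij}-2\Delta_i-2\Delta_j)s_is_j
\]
relative to the uniform law. The two sums have at most $d^2$ terms, each of magnitude at most $40\delta/\theta=1/d^2$. The density is thus nonnegative. Under it, $\E\sigma_i=1/2+\Delta_i$ and $\E\sigma_i\sigma_j=1/4+\Delta_{ij}$. Consequently
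\[
 \mu'_b=(1-\theta)\mu_b+\theta\nu_b
\]
has marginals $x'$ and the prescribed moments on pairs of types. Nonnegativity of $g_b$ gives $\E_{\mu'_b}g_b\ge(1-\theta)\E_{\mu_b}g_b$. Lemma~\ref{lem:projection} now yields the stated value.

\emph{Semidefiniteness.} Border the matrix $X'$ on the types by a row and column indexed by $0$, with entries $1$ and $x'_c$. The bordered matrix is the sum of three matrices:
\begin{itemize}
\item $1-\theta$ times the Gram matrix of $(1,0)$ and the vectors $(\bar x_c,\bar\bv_c)$;
\item $\theta$ times the outer square of $(1,\frac12,\ldots,\frac12)$;
\item the diagonal matrix with entry zero at $0$ and entry $(1-\theta)\bigl[\bar x_c(1-\bar x_c)-\|\bar\bv_c\|^2\bigr]+\theta/4$ at $c$.
\end{itemize}
By \eqref{eq:seven}, the last entries are at least $\theta/4-8\delta\ge0$. The bordered matrix is therefore the Gram matrix of some vectors $e_0,e_c$.

Fix a component $b$. In $L^2(\mu'_b)$, the constant $1$ and the heavy variables have the same inner products as $e_0$ and the corresponding $e_c$. Extend this isometry to all of $L^2(\mu'_b)$, using new orthogonal directions, and assign to each private coordinate of $b$ the image of its variable. No private coordinate is assigned twice. The resulting Gram matrix extends $X'$ and agrees with every $\mu'_b$. Its Schur complement is $X'-x'x'^\top\succeq0$.
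\end{proof}

For a set $A$ of types, let $\hat y^A$ be obtained from $\hat x$ by setting the types outside $A$ to zero.

\begin{lemma}[Enumeration]\label{lem:enumeration}
We have $F(y^A)\ge F'(\hat y^A)$ for every $A$, and
\begin{equation}\label{eq:enumeration}
 \max_AF'(\hat y^A)\ge(1-\eta)^{d+1}B_{f'}(x').
\end{equation}
Inequality \eqref{eq:enumeration} remains true if the components of $f'$ receive arbitrary nonnegative weights.
\end{lemma}
\begin{proof}
A good component has the same value at $y^A$ and $\hat y^A$, and the discarded components are nonnegative. This proves the first claim.

Lemma~\ref{lem:basic}(iii) and $x'\le(1+\eta)\hat x$ give $B_{f'}(\hat x)\ge(1-\eta)B_{f'}(x')$. Take a vertex of $[0,\hat x]$ attaining $B_{f'}(\hat x)$, and raise its zero private coordinates to their values in $\hat x$. The result is some $\hat y^A$. Within one component, independent sampling selects none of the raised coordinates with probability at least $(1-\eta)^d$. By nonnegativity, the component retains at least this fraction of its value. The argument did not use the weights.
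\end{proof}

\subsection{The guarantee and its computability}
\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Since $f'$ is a $\Lambda$-sum, $B_{f'}(x')\ge\rho(\Lambda)L_{f'}(x')$. Lemmas~\ref{lem:repair} and~\ref{lem:enumeration} show that Algorithm~\ref{alg:main} finds $y\le x$ with
\[
 F(y)\ge(1-\eta)^{d+3}\rho(\Lambda)V\ge(1-\eta)^{d+3}\rho(\Lambda)\bigl(\max_\K F-\eps'\bigr).
\]
Down-closedness gives $y\in\K$. There are polynomially many seeds and at most $2^{n_0}$ candidates for each. Choose $\eta\le\eps/(2d+6)$.

For a matroid, pipage rounding loses nothing. The values of $f$ have a common denominator $D$ of polynomial length, so a positive optimum is at least $1/D$. Taking $\eps'=\eps/(2D)$ absorbs the additive error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Splitting a component into a nonnegative combination of other local functions preserves $F$ and cannot decrease $L_f$, because the pieces may reuse its law. We may thus replace $\Lambda_d$ by the finitely many rational generators of its polyhedral cones. Assume from now on that $\Lambda$ is finite.

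Let $\rho^{(n)}$ be the first infimum in \eqref{eq:constants} restricted to ground sets of size at most $n$, and take $n=n_0+d(2^{n_0}+1)$. Given $f$ and $x$, fold an optimal solution at $x$. Consider the numbers $F'(\hat y^A)$ together with the value of the repaired solution. There are at most $2^{n_0}+1$ of them, and each is linear in the weights. By Carath\'eodory's theorem for cones, some nonnegative weights supported on at most $2^{n_0}+1$ components preserve them all. The resulting sum $f''$ uses at most $n$ coordinates. Lemmas~\ref{lem:repair} and~\ref{lem:enumeration} give
\[
 L_{f''}(x')\ge(1-\eta)^2L_f(x),\qquad B_{f''}(x')\le(1-\eta)^{-d-1}B_f(x).
\]
Hence $\rho(\Lambda)\le\rho^{(n)}\le(1-\eta)^{-d-3}\rho(\Lambda)$.

On $n$ coordinates there are finitely many distinct components, and repeated components can be merged by averaging their laws. By Lemma~\ref{lem:basic}(ii), the assertion $\rho^{(n)}<t$ for rational $t>0$ is then a first-order sentence over the reals. Such sentences are decidable~\cite{Tar51}.
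\end{proof}

\part{Explicit-input hardness}\label{part:hard}
\section{A transversal matroid that imposes a lower box}\label{sec:gadget}
We construct the constraint used in the reduction and prove its two properties: dictators are bases, and low-influence independent sets have bounded smoothed density.

\subsection{Biased cubes}
Fix a rational $p\in(0,1)$ and let $\pi_p$ be the product law on $\{0,1\}^R$ with marginals $p$. Expectations and norms in this section refer to $\pi_p$. Each function $z$ has an orthonormal expansion
\[
 z(\omega)=\sum_{J\subseteq[R]}\widehat z(J)\prod_{j\in J}\frac{\omega_j-p}{\sqrt{p(1-p)}}.
\]
Let $D_jz(\omega)$ be the value of $z$ with $\omega_j=1$ minus its value with $\omega_j=0$. The \emph{influence} of $j$ is
\[
 \Inf_j(z)=\sum_{J\ni j}\widehat z(J)^2=p(1-p)\|D_jz\|_2^2.
\]
Fix $\gamma\in(0,1)$. The operator $T$ averages over resampling each coordinate independently with probability $\gamma$. It is self-adjoint, preserves means and nonnegativity, and multiplies $\widehat z(J)$ by $(1-\gamma)^{|J|}$. In particular $D_jT=(1-\gamma)TD_j$. Since $r(1-\gamma)^{2r}\le1/\gamma$ for all $r\ge0$,
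\begin{equation}\label{eq:total}
 \sum_j\Inf_j(Ty)\le1/\gamma\qquad\text{for }y:\{0,1\}^R\to[0,1].
\end{equation}
The hypercontractive inequality for biased bits~\cite[Chapter~10]{OD14} gives an exponent $q=q(p,\gamma)>2$ such that
\begin{equation}\label{eq:hyper}
 \|Tz\|_q\le\|z\|_2\qquad\text{for all $R$ and all $z$}.
\end{equation}

\subsection{The matroid}
Choose a positive integer $D$ such that all the numbers $D\pi_p(\omega)$ and $Dp\,\pi_p(\omega)$ are integers.

\begin{definition}\label{def:gadget}
At each $\omega\in\{0,1\}^R$, place $D\pi_p(\omega)$ \emph{elements} and $Dp\,\pi_p(\omega)$ \emph{slots}. A slot at $\omega$ is adjacent to all elements at the points $\omega\vee e_j$, $j\in[R]$. The transversal matroid $\M_{p,R}$ declares a set of elements independent if it can be matched into the slots.
\end{definition}

The \emph{density} of a set of elements is the function $y$ that records the selected fraction at each point. The $j$th \emph{dictator} is the set with density $y(\omega)=\omega_j$. For a function $h$, put
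\[
 h^*(\omega)=\max_{j\in[R]}h(\omega\vee e_j).
\]
Call $y:\{0,1\}^R\to[0,1]$ \emph{$p$-admissible} if
\begin{equation}\label{eq:admissible}
 \E[yh]\le p\,\E[h^*]\qquad\text{for every }h\ge0.
\end{equation}
Admissibility is preserved by convex combinations and by permutations of the coordinates.

\begin{lemma}[Dictators and independent sets]\label{lem:dictator}
Every dictator is a base of $\M_{p,R}$. The density of every independent set is $p$-admissible, and the density of every base has mean $p$.
\end{lemma}
\begin{proof}
Let $\omega_j=1$. The slots at $\omega$ and $\omega-e_j$ are adjacent to the elements at $\omega$. Their number is
\[
 Dp\,\pi_p(\omega)\left(1+\frac{1-p}{p}\right)=D\pi_p(\omega).
\]
The $j$th dictator is thus perfectly matched to the set of all slots. It is a base, and the rank is $Dp$. This also gives the mean of every base.

Now match an independent set into the slots. If an element at $\omega'$ uses a slot at $\omega$, then $h(\omega')\le h^*(\omega)$. Sum over the matching, add the nonnegative terms of the unused slots, and divide by $D$.
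\end{proof}

\begin{lemma}[Flatness]\label{lem:flat}
For all $p,\gamma\in(0,1)$ and $\xi>0$, there is $\tau>0$, independent of $R$, with the following property. If $y$ is $p$-admissible and all influences of $z=Ty$ are at most $\tau$, then
\[
 \E[z-p]_+\le\xi.
\]
\end{lemma}
\begin{proof}
Put $\varphi=[z-p]_+$ and test \eqref{eq:admissible} with $h=T\varphi\ge0$. The left side is
\[
 \E[y\,T\varphi]=\E[z\varphi]=\E[\varphi^2]+p\,\E\varphi.
\]
For the right side, use $\E h=\E\varphi$ and $h^*\le h+\max_j|D_jh|$. We obtain
\[
 \E[\varphi^2]\le\E\max_j|D_jh|\le\Bigl(\sum_j\|D_jh\|_q^q\Bigr)^{1/q}.
\]
The positive part is $1$-Lipschitz, so $|D_j\varphi|\le|D_jz|$. By \eqref{eq:hyper}, $\|D_jh\|_q\le\|D_j\varphi\|_2\le\|D_jz\|_2$. Together with \eqref{eq:total}, this gives
\[
 (\E\varphi)^2\le\E[\varphi^2]
 \le\frac{\bigl(\sum_j\Inf_j(z)^{q/2}\bigr)^{1/q}}{\sqrt{p(1-p)}}
 \le\frac{\bigl(\tau^{q/2-1}/\gamma\bigr)^{1/q}}{\sqrt{p(1-p)}}.
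\]
Because $q>2$, the last expression tends to zero with $\tau$.
\end{proof}

\section{From recovery gaps to hardness}\label{sec:reduction}
We place a copy of the matroid on every long code of a dictatorship test. Lemma~\ref{lem:flat} then turns the usual Gaussian rounding in the soundness proof into downward recovery.

\subsection{Unique Games and invariance}\label{sec:ug}
A \emph{unique game} consists of a bipartite graph with a permutation $\varpi_{uv}$ of $[R]$ on each edge $(u,v)$. A labeling $\ell$ satisfies the edge if $\ell(v)=\varpi_{uv}(\ell(u))$. The \emph{value} is the largest fraction of edges satisfied by a labeling. We do not assume regularity.

A problem is \emph{UG-hard} if there is $\zeta>0$ such that, for each fixed $R$, distinguishing value at least $1-\zeta$ from value at most $\zeta$ reduces to it in polynomial time. The Unique Games Conjecture, stated as a theorem in~\cite[Theorem~1.1]{OpenAI26}, says that for every $\zeta\in(0,1/2)$ this distinction is NP-hard for some $R$.

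We use the following standard form of the invariance principle~\cite{MOO10,Mos10,IM12}. Appendix~\ref{app:invariance} recalls its proof.

\begin{lemma}[Invariance]\label{lem:invariance}
Let $\mu$ be a law on $\{0,1\}^r$ with marginals $p_i\in(0,1)$. Let $\Psi:\R^r\to\R$ be Lipschitz, $\gamma\in(0,1)$, and $\xi>0$. There is $\tau>0$ such that the following holds for every $R$.

For $i\in[r]$, let $y_i:\{0,1\}^R\to[0,1]$, and suppose that all influences of $z_i=Ty_i$ under $\pi_{p_i}$ are at most $\tau$. Put $Q_i(t)=\sum_J\widehat z_i(J)\prod_{j\in J}t_j$. For $j\in[R]$, draw the columns $(\omega^i_j)_i$ independently from $\mu$. Draw the columns $(Z^i_j)_i$ independently from the centered Gaussian law whose covariance is the correlation matrix of $\mu$. Then
\[
 \bigl|\E\Psi\bigl(z_1(\omega^1),\ldots,z_r(\omega^r)\bigr)-\E\Psi\bigl(Q_1(Z^1),\ldots,Q_r(Z^r)\bigr)\bigr|\le\xi.
\]
\end{lemma}

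\subsection{The transfer theorem}
\begin{theorem}[Gap transfer]\label{thm:transfer}
Fix a $\Lambda$-sum $f$ on $N$, a point $x\in[0,1]^N$, and $\eps>0$. There is $\zeta>0$ such that, for every fixed $R$, a polynomial-time reduction maps unique games over $[R]$ to pairs $(f^*,\M)$ with the following properties. The function $f^*$ is a $\Lambda$-sum, and $\M$ is a direct sum of transversal matroids whose sizes do not depend on the game.
\begin{enumerate}[label=(\roman*)]
\item If the game has value at least $1-\zeta$, some base has $f^*(S)\ge L_f(x)-\eps$.
\item If the game has value at most $\zeta$, every independent set has $f^*(S)\le B_f(x)+\eps$, and every base has $f^*(S)\le F(x)+\eps$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Rational data.} Take an optimal solution at $x$ and mix into it a small multiple of the solution given by the uniform law on $\{0,1\}^N$. Every $\mu_b$ becomes strictly positive and $X-xx^\top$ becomes positive definite. These conditions are open, and the remaining constraints are rational linear equations. We can therefore move to a nearby rational solution with rational weights. The value, $F(x)$, and $B_f(x)$ vary continuously. It thus suffices to treat a rational solution with $x\in(0,1)^N$, and to prove (i) with its value $V$ in place of $L_f(x)$. We may also assume $\max g_b>0$ for all $b$.

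\emph{Parameters.} Choose rational $\gamma,\xi\in(0,1)$ with $2d\gamma M_f\le\eps$ and $(2d+2)\xi M_f\le\eps$. Define
\[
 \psi_i(t)=\min\{\max\{t,0\},x_i\},\qquad
 \Psi_b(t)=G_b\bigl((\psi_i(t_i))_{i\in N_b}\bigr).
\]
On the cube, $G_b$ is Lipschitz in each coordinate with constant $\max g_b$, so $\Psi_b$ is Lipschitz. Choose $\tau\in(0,1)$ that satisfies Lemma~\ref{lem:flat} for every $p=x_i$. Require it also to satisfy Lemma~\ref{lem:invariance} for every pair $(\mu_b,\Psi_b)$, with error $\xi\max g_b$. Put
\[
 \zeta=\min\left\{\gamma,\frac{\xi\gamma\tau^2}{4|N|}\right\}.
\]

\emph{Construction.} For every right vertex $v$ of the game and every $i\in N$, create a copy of $\M_{x_i,R}$, called the \emph{cloud} $(v,i)$. Let $\M$ be the direct sum of the clouds. A permutation acts on the cube by $(\varpi\cdot\omega)_{\varpi(j)}=\omega_j$. For each component $b$, consider the following experiment.
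\begin{enumerate}
\item Choose a left vertex $u$ with probability proportional to its degree. For each $i\in N_b$, independently choose a uniform neighbor $v_i$ of $u$.
\item Draw $(\omega^i)_{i\in N_b}$ with $R$ independent columns of law $\mu_b$.
\item Obtain $\tilde\omega^i$ from $\omega^i$ by resampling each bit independently with probability $\gamma$, using bias $x_i$.
\item For each $i\in N_b$, choose a uniform element at the point $\varpi_{uv_i}\cdot\tilde\omega^i$ of the cloud $(v_i,i)$.
\end{enumerate}
For each outcome, $f^*$ has a component that applies $g_b$ to the chosen elements. Its weight is $w_b$ times the probability of the outcome. The chosen elements lie in different clouds, so $f^*$ is a $\Lambda$-sum. For fixed $f$ and $R$, there are polynomially many outcomes.

\emph{Completeness.} Let $\ell$ satisfy at least a $1-\zeta$ fraction of the edges. In the cloud $(v,i)$, select the $\ell(v)$th dictator. The union is a base by Lemma~\ref{lem:dictator}. Each $(u,v_i)$ is a uniform edge. With probability at least $1-d\zeta-d\gamma$, all these edges are satisfied and no bit in column $\ell(u)$ is resampled. This event is independent of the $\omega^i$. When it occurs, the selected elements form the pattern $(\omega^i_{\ell(u)})_i$, whose law is $\mu_b$. Hence $f^*(S)\ge(1-2d\gamma)V\ge V-\eps$.

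\emph{Averaged densities.} Suppose that the game has value at most $\zeta$, and let $S$ be independent. Write $y_{v,i}$ for its density in the cloud $(v,i)$. For a left vertex $u$, put
\[
 y_{u,i}(\omega)=\E_{v\sim u}\,y_{v,i}(\varpi_{uv}\cdot\omega),\qquad z_{u,i}=Ty_{u,i}.
\]
By Lemma~\ref{lem:dictator}, each $y_{u,i}$ is $x_i$-admissible. Given $u$ and the $\omega^i$, the elements in step~4 are independent, and the $i$th lies in $S$ with probability $z_{u,i}(\omega^i)$. Therefore
\begin{equation}\label{eq:value}
 f^*(S)=\E_u\Theta_u,\qquad
 \Theta_u=\sum_bw_b\,\E\,G_b\bigl((z_{u,i}(\omega^i))_{i\in N_b}\bigr).
\end{equation}

\emph{Decoding.} Call $u$ \emph{influential} if $\Inf_j(z_{u,i})>\tau$ for some $i$ and $j$, and in that case label it by such a $j$. Convexity of influences gives
\[
 \E_{v\sim u}\Inf_{\varpi_{uv}(j)}(Ty_{v,i})>\tau.
\]
Influences are at most one. For at least a $\tau/2$ fraction of the neighbors $v$, the label $\varpi_{uv}(j)$ therefore belongs to the list
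\[
 \{j':\Inf_{j'}(Ty_{v,i'})\ge\tau/2\text{ for some }i'\in N\}.
\]
By \eqref{eq:total}, this list has at most $2|N|/(\gamma\tau)$ members. Label each $v$ uniformly from its list, and label all remaining vertices arbitrarily. If $u$ were influential with probability greater than $\xi$, the expected satisfied fraction would exceed $\xi\gamma\tau^2/(4|N|)\ge\zeta$. Influential vertices thus contribute at most $\xi M_f$ to \eqref{eq:value}.

\emph{Soundness for independent sets.} Fix a vertex $u$ that is not influential. Lemma~\ref{lem:flat} gives $\E|z_{u,i}-\psi_i(z_{u,i})|\le\xi$. Replacing each $G_b$ by $\Psi_b$ therefore changes $\Theta_u$ by at most $d\xi M_f$.

Since $X-xx^\top\succeq0$, there is a centered Gaussian vector in $\R^N$ with covariance entries
\[
 \frac{X_{ii'}-x_ix_{i'}}{\sqrt{x_i(1-x_i)\,x_{i'}(1-x_{i'})}}.
\]
Its restriction to $N_b$ has the correlation matrix of $\mu_b$. Take $R$ independent copies $(Z^i_j)_{i\in N}$, and let $Q_{u,i}$ be the polynomial of $z_{u,i}$ in Lemma~\ref{lem:invariance}. Define a random point $Y$ by $Y_i=\psi_i(Q_{u,i}(Z^i))$. This point does not depend on $b$, and $0\le Y\le x$ always holds. Applying Lemma~\ref{lem:invariance} to every component gives
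\[
 \Theta_u\le\E F(Y)+(d+1)\xi M_f\le B_f(x)+(d+1)\xi M_f.
\]
Hence $f^*(S)\le B_f(x)+(d+2)\xi M_f\le B_f(x)+\eps$.

\emph{Soundness for bases.} If $S$ is a base, then it is a base in every cloud, so $\E z_{u,i}=x_i$. For $u$ not influential,
\[
 \E|z_{u,i}-x_i|=2\,\E[z_{u,i}-x_i]_+\le2\xi.
\]
Thus $\Theta_u\le F(x)+2d\xi M_f$, and $f^*(S)\le F(x)+\eps$.
\end{proof}

\subsection{Proofs of the threshold theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Choose $f$ and $x$ with $B_f(x)/L_f(x)<\rho(\Lambda)+\eps$. Apply Theorem~\ref{thm:transfer} with an error $\eps_1$ so small that
\[
 B_f(x)+\eps_1<(\rho(\Lambda)+\eps)(L_f(x)-\eps_1).
\]
An algorithm with factor $\rho(\Lambda)+\eps$ would distinguish the two cases. By pipage rounding, the multilinear maximum over the independence polytope equals the discrete maximum, so the same gap holds for the continuous problem. That polytope is a product of polytopes of constant dimension and has an explicit description of linear size.
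\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bases}]
Maximizing $\sum_bw_bg_b^+(x_{N_b})$ over the base polytope is a linear program, and its value bounds the optimum from above. Its optimizer satisfies $F(x)\ge\kappa(\Lambda)\sum_bw_bg_b^+(x_{N_b})$. Pipage rounding gives the approximation.

For hardness, choose $g\in\Lambda$ and $x$ with $G(x)/g^+(x)<\kappa(\Lambda)+\eps$. Apply Theorem~\ref{thm:transfer} to $f=g$, whose roof is $g^+$, and use the bound for bases.

Lemma~\ref{lem:basic}(i) gives $B_f\ge F\ge\kappa(\Lambda)L_f$. Restricting to sums with one component gives the second inequality in
\begin{equation}\label{eq:sandwich}
 \kappa(\Lambda)\le\rho(\Lambda)\le\inf_{g\in\Lambda,\,x}\frac{B_g(x)}{g^+(x)}.
\end{equation}
For monotone $g$ we have $B_g=G$, and the two ends coincide.
\end{proof}

\part{Explicit thresholds and a boundary}\label{part:values}
\section{Evaluating the thresholds}\label{sec:values}
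By the two theorems, any finite example with a poor recovery ratio is a hardness result. We match such examples with known recovery inequalities to obtain Table~\ref{tab:main}.

\subsection{Closed forms}
\begin{corollary}\label{cor:table}
The first six rows of Table~\ref{tab:main} hold.
\end{corollary}
\begin{proof}
\emph{Cuts.} For a hyperedge of size $d\ge2$, let $g(S)=1$ if $0<|S|<d$, and $g(S)=0$ otherwise. Put $s=\sum_ix_i$. Then $g^+(x)\le\min\{s,1,d-s\}$, and the AM--GM inequality gives
\[
 G(x)=1-\prod_i(1-x_i)-\prod_ix_i\ge\Phi(s):=1-(1-s/d)^d-(s/d)^d.
\]
The function $\Phi$ is concave, symmetric about $d/2$, and zero at zero. Hence $G\ge\Phi(1)g^+$. At $x_i=1/d$, a uniform singleton shows that $g^+(x)=1$. All partial derivatives of $G$ are nonnegative on $[0,x]$, so $B_g(x)=\Phi(1)$. By \eqref{eq:sandwich}, $\kappa=\rho=\Phi(1)$. For $d=2$ this is $1/2$.

\emph{Directed edges and quadratics.} A cut edge is the sum of two directed edges. The same example therefore gives $\rho\le1/2$ for both families. Every function in $\Lambda_2$ is a nonnegative combination of $1$, $x_i$, $1-x_i$, and $x_i(1-x_j)$. For each of these, the point $y_i=\min\{x_i,1/2\}$ retains half of the concave closure~\cite[Section~3]{Du26}. Thus $\rho_2\ge1/2$. The directed edge $x_1(1-x_2)$ has $G=t^2$ and $g^+=t$ at $(t,1-t)$, so $\kappa=0$.

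\emph{Monotone functions.} Every nonnegative monotone submodular function of arity at most $d$ satisfies $G\ge[1-(1-1/d)^d]g^+$; see \cite[Lemma~4.10]{CVZ14} and \cite[Theorem~7.1]{Du26}. Equality holds for $g(S)=\min\{1,|S|\}$ at $x_i=1/d$. Sums of copies of this function are the coverage functions of frequency $d$, and $d=2$ is vertex coverage.

\emph{Concave-cardinality functions.} These are the functions $g(S)=h(|S|)$ with $h$ nonnegative and concave. At arity $d$, \cite[Theorem~7.3]{Du26} shows that both ends of \eqref{eq:sandwich} equal $1-(1-1/d)^{d-1}$.
\end{proof}

The examples for cut edges and vertex coverage have two coordinates. Every edge produced by Theorem~\ref{thm:transfer} then joins a cloud $(v,1)$ to a cloud $(v',2)$. The thresholds $1/2$ and $3/4$ therefore hold even on bipartite graphs.

\subsection{Continuous quadratics and cubics}
A polynomial is \emph{DR-submodular} if all entries of its Hessian are nonpositive on the cube. Repeated variables are allowed, so its optimum may be fractional.

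\begin{corollary}\label{cor:poly}
Let $d\in\{2,3\}$ and $\eps>0$. Consider a nonnegative DR-submodular polynomial $P$ of degree at most $d$, given by rational coefficients, over a down-closed polytope. The factor $\rho_d-\eps$ is attainable in deterministic polynomial time, up to any prescribed additive error. The factor $\rho_d+\eps$ is UG-hard.
\end{corollary}
\begin{proof}
The multilinear extension of a $\Lambda_d$-sum is such a polynomial, so Theorem~\ref{thm:main}(b) gives the hardness.

By \cite[Theorem~4.2 and Proposition~4.3]{Du26}, one can write $P$ in polynomial time as a nonnegative combination of terms $G(x_{i_1},\ldots,x_{i_r})$ with $g\in\Lambda_d$. The indices in a term may repeat. Create $m$ copies $z_{i,1},\ldots,z_{i,m}$ of each variable, and let $\bar z_i$ be their mean. Replace each term by the average of $G(z_{i_1,a_1},\ldots,z_{i_r,a_r})$ over the tuples of distinct $a_1,\ldots,a_r\in[m]$. The result $F$ is the multilinear extension of a $\Lambda_d$-sum, and $F(z)=P(x)$ when all copies of each variable equal $x_i$.

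Averaging instead over all tuples gives $P(\bar z)$. At least a $1-d^2/m$ fraction of the tuples have distinct entries, so $P(\bar z)\ge(1-d^2/m)F(z)$. Apply Theorem~\ref{thm:main}(a) over the down-closed polytope $\{z\in[0,1]^{N\times[m]}:\bar z\in\K\}$, with $m$ a large constant, and return $\bar z$.
\end{proof}

We do not know $\rho_3$ in closed form. A five-cycle shows that it is smaller than $\rho_2$.

\begin{proposition}\label{prop:cubic}
We have $\dfrac8{17}\le\rho_3\le\dfrac{27-5\sqrt5}{52-9\sqrt5}<0.4963$.
\end{proposition}
\begin{proof}
By \cite[Proposition~4.3 and Lemma~4.4]{Du26}, one fixed mixture of two downward maps retains $8/17$ of $g^+$ for every $g\in\Lambda_3$. With Lemma~\ref{lem:basic}(i), this gives the lower bound.

Put $p=1/\sqrt5$, $\beta=5(1-p)$, and $\alpha=\beta+p-3/5$. For $0<\eta<1$, with indices modulo five, let
\[
 F=\frac\alpha\eta\,a(1-s)+\frac\beta5\sum_is(1-t_it_{i+1})+\frac1{10p}\sum_i(t_i+t_{i+1}-2t_it_{i+1}).
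\]
Take the marginals $a=\eta$, $s=1-\eta$, and $t_i=p$. In the local laws, let $a=1-s$ and $t_it_{i+1}=0$ always hold, and let $s$ be independent of the $t_i$. Give nonadjacent $t_i$ the second moment $(1-p)/2$. Their covariance matrix is circulant, with eigenvalues $0$ and $p+(1-p)\cos(4\pi j/5)\ge0$ for $1\le j\le4$. We obtain a solution of value $\alpha+\beta(1-\eta)+1$.

In the lower box it is optimal to take $a=\eta$. Suppose that $k$ of the $t_i$ equal $p$, the others are zero, and the retained vertices span $e$ edges. Then
\[
 F=\alpha(1-s)+\beta s(1-p^2e/5)+(k-pe)/5.
\]
At $s=1$ this equals $\beta+(k-e)/5\le\beta+2/5$. At $s=0$ it is largest for $k=5$, where it equals $\alpha+1-p=\beta+2/5$. Since $F$ is affine in $s$, the lower-box value is at most $\beta+2/5$. As $\eta\downarrow0$, the resulting bound on the ratio tends to $(\beta+2/5)/(\alpha+\beta+1)$, which is the stated number.
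\end{proof}

\section{A boundary: partition matroids}\label{sec:partition}
The transversal matroids in Theorem~\ref{thm:main}(b) cannot be replaced by partition matroids. The following algorithm allows any number of parts. It refines a linear-programming solution by a semidefinite step, in the spirit of Feige and Langberg's result for one cardinality constraint~\cite{FL01}.

\begin{proposition}\label{prop:partition}
For some absolute constant $c_0>0$, maximum cut over the independent sets of a partition matroid has a randomized polynomial-time approximation with expected factor $1/2+c_0$.
\end{proposition}
\begin{proof}
Let part $P$ have capacity $k_P$. Maximize the roof over the independence polytope after adding the valid inequalities
\[
 X_{ij}\ge0,\qquad \sum_{j'\in P}X_{ij'}\le k_Px_i\qquad(i,j\in P).
\]
Let $\bv_i$ factor $X-xx^\top$, and let $\delta>0$ be a small absolute constant. Numerical errors can be made exponentially small as in Lemma~\ref{lem:solve}, and are absorbed by the error terms below.

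An edge $e=ij$ has roof value $\ell_e=x_i+x_j-2X_{ij}$ and multilinear value $G_e=x_i+x_j-2x_ix_j$. Put $s=\min\{x_i+x_j,2-x_i-x_j\}$. Then $\ell_e\le s\le1$ and
\[
 2G_e-\ell_e=(s-\ell_e)+s(1-s)+(x_i-x_j)^2\ge0.
\]
Call $e$ \emph{tight} if $G_e<(1/2+\delta^4)\ell_e$. Each of the three terms is then below $2\delta^4s$. A tight edge therefore satisfies
\[
 x_i,x_j=\tfrac12+O(\delta^2),\qquad \ip{\bv_i}{\bv_j}=\tfrac12(G_e-\ell_e)=-\tfrac14+O(\delta^4).
\]
If the other edges carry at least a $\delta^2/4$ fraction of the roof value, then $x$ itself has factor $1/2+\delta^6/4$. Assume that they do not.

Let $H$ be the set of endpoints of tight edges, and let $Z$ be a standard Gaussian vector. For $i\in H$, put $z_i=x_i+\delta\ip Z{\bv_i}$ and let $\tilde z_i$ be its truncation to $[0,1]$. Gaussian tails give $\|\tilde z_i-z_i\|_2=O(\delta^2)$.

Fix a part meeting $H$ and put $m=\sum_{i\in H\cap P}x_i$, so that $|H\cap P|/3\le m\le k_P$. The added inequalities give $\|\sum_{i\in H\cap P}\bv_i\|^2\le m(k_P-m)$. For a standard normal variable $W$, we therefore have
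\[
 \sum_{i\in H\cap P}z_i\le m+\delta\sqrt{m(k_P-m)}\,|W|\le k_P+\delta^2mW^2/4.
\]
The excess of $\sum_{i\in H\cap P}\tilde z_i$ over $k_P$ thus has $L^2$ norm $O(\delta^2k_P)$. Multiply these $\tilde z_i$ by the largest $\lambda_P\le1$ that meets the capacity. Then $\|1-\lambda_P\|_2=O(\delta^2)$.

Setting the coordinates outside $H$ to zero gives a feasible point $y$. For $i\in H$, the variable $y_i-1/2$ differs from $\delta\ip Z{\bv_i}$ by $O(\delta^2)$ in $L^2$. A tight edge therefore has expected value
\[
 \tfrac12-2\,\E\bigl[(y_i-\tfrac12)(y_j-\tfrac12)\bigr]=\tfrac12+\tfrac{\delta^2}2-O(\delta^3)\ge\bigl(\tfrac12+\tfrac{\delta^2}4\bigr)\ell_e.
\]
The expected factor is at least $(1/2+\delta^2/4)(1-\delta^2/4)\ge1/2+\delta^2/16$. In either case, finish with pipage rounding.
\end{proof}

\section{Further questions}\label{sec:questions}
\begin{description}
\item[The cubic constant.] The number $\rho_3$ is computable, but the procedure is far from practical. What is its value, and does a simple Gaussian recovery rule attain it?
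\item[Large arity.] The sequence $\rho_d$ is nonincreasing. Is its limit the value-oracle threshold, or do explicit local sums remain easier at every arity?
\item[Restricted matroids.] Our reduction does not produce uniform matroids, so it does not settle the cardinality questions of~\cite{Du26}. What are the exact thresholds for partition, laminar, and graphic matroids?
\end{description}

\appendix
\section{The invariance principle}\label{app:invariance}
We recall the replacement argument of~\cite{MOO10,Mos10,IM12} for Lemma~\ref{lem:invariance}. All constants below are independent of $R$.

Truncate each $Q_i$ at degree $D$. For fixed $i$, its inputs are independent and standardized in both experiments. Truncation therefore changes $Q_i$ by at most $(1-\gamma)^D$ in $L^2$. Next, convolve $\Psi$ with a narrow smooth kernel, obtaining a uniformly close function with bounded third derivatives. Choose $D$ and the kernel so that these two steps cost at most $\xi/2$ in total.

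Replace the standardized Boolean columns by the Gaussian columns, one at a time. Each truncated polynomial is affine in its $j$th input. The two versions of column $j$ have the same first and second moments, and both are independent of the other columns. By Taylor's theorem, the $j$th replacement changes the expectation by $O(\sum_i\E|\partial_jQ_i|^3)$.

Hypercontractivity for multilinear polynomials of degree at most $D$ in independent biased bits and Gaussians bounds this by $O(\sum_i\Inf_j(z_i)^{3/2})$. By \eqref{eq:total}, the sum over $j$ is $O(r\sqrt\tau/\gamma)$. It is at most $\xi/2$ for small $\tau$.

\end{document}
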